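\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\dom}{\mathsf{D}}

\title{The Kato square root problem under a Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Kato square root estimate for second order elliptic systems in divergence form follows from Sobolev's inequality alone. On any open set in $\R^d$, $d\ge3$, with Dirichlet, Neumann or mixed boundary conditions, it holds as soon as the form domain embeds into $L^{2d/(d-2)}$. In the plane a Gagliardo--Nirenberg inequality suffices. Neither an extension operator nor a Poincar\'e inequality is needed, so the result covers all bounded John domains and all open sets with the cone condition. The same proof gives the homogeneous estimate on every complete non-compact doubling manifold with a Gaussian upper bound for the heat kernel.
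\end{abstract}

\maketitle

\section{Introduction and main results}

On an open set $O\subseteq\R^d$, $d\ge2$, consider an $(m\times m)$-system
\[
Lu=-\sum_{i,j}\partial_i(a_{ij}\partial_ju)-\sum_i\partial_i(b_iu)+\sum_jc_j\partial_ju+a_0u
\]
with bounded measurable complex coefficients. The boundary conditions are encoded in a closed subspace $V$ of $W^{1,2}(O)$ that contains $W^{1,2}_0(O)$. We call $V$ \emph{admissible} if it is stable under complex conjugation, under multiplication by bounded Lipschitz functions on $\R^d$, and under $(u_1,\dots,u_n)\mapsto g(u_1,\dots,u_n)$ for real $u_i$ and Lipschitz maps $g:\R^n\to\R$ with $g(0)=0$. This includes Dirichlet and Neumann conditions, and mixed conditions with any closed Dirichlet part $D\subseteq\partial O$.

We realize $L$ in $L^2(O)^m$ through its sesquilinear form $a$ on $V^m$ and assume G\aa rding's inequality
\[
\Re a(u,u)\ge\lambda\big(\|u\|_2^2+\|\nabla u\|_2^2\big)\qquad(u\in V^m).
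\]
The Kato problem asks whether the maximal accretive square root of $L$ has domain $V^m$. Bechtel, Egert and Haller-Dintelmann \cite{BEH} formulate the goal of finding minimal geometric assumptions for this. We prove that Sobolev's inequality is enough.

\begin{theorem}\label{thm:main}
Let $O\subseteq\R^d$ be open and let $V$ be admissible. Suppose that for some $q>2$ with $\theta:=\frac d2-\frac dq\le1$ we have
\begin{equation}\label{GN}
\|u\|_q\le C_S\|u\|_{W^{1,2}(O)}^{\theta}\|u\|_2^{1-\theta}\qquad(u\in V).
\end{equation}
Then $\dom(\sqrt L)=V^m$ and
\[
\|\sqrt Lu\|_2\approx\|u\|_2+\|\nabla u\|_2\qquad(u\in V^m).
\]
The constants depend only on $d$, $m$, $q$, $C_S$, $\lambda$ and an upper bound for the coefficients.
\end{theorem}

For $d\ge3$ and $\theta=1$, assumption \eqref{GN} is the embedding $V\subseteq L^{2d/(d-2)}(O)$.

\begin{corollary}\label{cor}
The conclusion of Theorem~\ref{thm:main} holds in each of the following cases.
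\begin{enumerate}
\item $O$ is a bounded John domain, or satisfies the interior cone condition, and $V$ is any admissible space, for instance $W^{1,2}(O)$.
\item $D\subseteq\partial O$ is any closed set, $O$ is locally uniform near $\partial O\setminus D$ in the sense of \cite{BEH}, and $V=W^{1,2}_D(O)$.
\item $O$ is any open set and $V=W^{1,2}_0(O)$.
\end{enumerate}
\end{corollary}

The problem on $\R^d$ was solved in \cite{AHLMT,AHMT}. Lipschitz domains were treated in \cite{AT}, and mixed conditions in \cite{AKM2,EHT}. The most general geometry that we know of in the literature is that of \cite{BEH}, which is case (2) with the additional requirement that $D$ be Ahlfors--David regular. See \cite{BHSTW} for a second order approach and \cite{BR} for Robin conditions.

In \cite{AT,AKM2,EHT,BEH} the space $V$ has an extension operator into $W^{1,2}(\R^d)$, and the harmonic analysis rests on Poincar\'e's inequality. Both can fail in case (1). A simple example is $O=(-1,1)^d\setminus F$, where $F$ is an arbitrary closed subset of $\{x_d=0\}$. If this wall has holes that are tiny compared to their mutual distance, then there is no scale-invariant Poincar\'e inequality, even for the inner metric of $O$.

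The same phenomenon occurs on manifolds.

\begin{theorem}\label{thm:mfd}
Let $X$ be a complete, connected, non-compact Riemannian manifold with volume $\mu$ and heat kernel $p_t$. Suppose that
\[
\mu(B(x,2r))\le C\mu(B(x,r)),\qquad p_{r^2}(x,x)\le\frac{C}{\mu(B(x,r))}\qquad(x\in X,\ r>0).
\]
Let $O=X$, or let $O$ be any open subset, and put $V=W^{1,2}_0(O)$. Let $L=-\operatorname{div}A\nabla$, where $A$ is bounded and measurable and $\Re\int A\nabla u\cdot\overline{\nabla u}\,d\mu\ge\lambda\|\nabla u\|_2^2$ on $V^m$. Then $\dom(\sqrt L)=V^m$ and $\|\sqrt Lu\|_2\approx\|\nabla u\|_2$.
\end{theorem}

These are the hypotheses under which Coulhon and Duong \cite{CD} bounded the Riesz transform of the Laplacian on $L^p$ for $1<p\le2$. In dimension $n\ge3$ they hold on the connected sum of two copies of $\R^n$, where the scale-invariant Poincar\'e inequality fails. By \cite{MS} they also hold on complete minimal submanifolds of Euclidean space with volume growth $O(r^n)$, without any curvature bound. Earlier Kato estimates on manifolds assume compactness or bounds on the geometry \cite{AKM1,Mor,BM,AMR}. McIntosh's question about homogeneous estimates on manifolds was recently addressed for cylinders by Brocchi and Ros\'en \cite{BrR}.

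Both theorems are special cases of Theorem~\ref{thm:gen}, which is set in a metric measure space. Its proof does not use the Euclidean result. The guiding idea is to let spaces of bounded dimension, about which nothing else is known, play the role of the constant functions. There are three steps, carried out in Sections~\ref{sec:poincare}--\ref{sec:tb}.

\subsection*{Step 1: A Poincar\'e inequality up to finite rank}
From Sobolev's inequality we construct for each ball a space of bounded dimension that approximates all functions in $V$. The essential point is that the errors are summable over families of balls whose centers are allowed to accumulate (Proposition~\ref{prop:poincare}). This plays the part that the self-improvement theorem of Keith and Zhong \cite{KZ} has in spaces with a Poincar\'e inequality. We use a truncation estimate as in \cite{BG}, a localization in the target space in the spirit of \cite{LOT}, and a $TT^*$ argument.

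\subsection*{Step 2: Gradients of solutions are almost finite-dimensional}
We show that gradients of solutions lie in spaces of bounded dimension up to errors that are square summable over all locations and scales (Proposition~\ref{prop:approx}). This is an analogue of Dorronsoro's theorem \cite{Dor}. The use of determinants goes back to the dimension bounds for harmonic functions in \cite{CM,Kle}.

\subsection*{Step 3: A $T(b)$ theorem without Carleson measures}
Theorem~\ref{thm:tb} replaces the stopping time argument of \cite{AHLMT}. A Bellman function gives estimates for all positive values of a parameter, whereas we need the value $-1$. Finite dimensionality allows us to extrapolate. The idea of exploiting rational dependence on a parameter comes from the matrix weighted Carleson embedding theorem of Culiuc and Treil \cite{CT}.

\subsection*{Scope}
We do not claim that \eqref{GN} is necessary, and we do not treat $L^p$ estimates or general perturbed Dirac operators.

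\subsection*{Notation}
Balls are open and come with a center and a radius $r(B)$. We write $\|\cdot\|$ for $L^2$-norms, $\|\cdot\|_U$ for the $L^2$-norm on $U$, and $(\cdot\,,\cdot)$ for inner products. Implicit constants depend only on $m$, the coefficient bounds and the constants in (H1) and (H4) below. They never depend on the families of balls involved.

\section{The geometric setup}\label{sec:geometry}

\subsection{Hypotheses}
Let $X$ be a separable metric space with a Borel measure $\mu$ and let $O\subseteq X$ be a Borel set. Functions on $O$ are extended by zero. Let $E$ be the complexification of a separable real Hilbert space and let
\[
\nabla:V\subseteq L^2(O)\to L^2(O;E)
\]
be a closed, densely defined operator that commutes with conjugation. We put $V(U):=\{v\in V:v=0\text{ a.e.\ outside }U\}$, fix $r_0\in(0,\infty]$ and assume the following.

\begin{enumerate}
\item[(H1)] $0<\mu(2B)\le C\mu(B)<\infty$ whenever $r(B)<r_0$.
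\item[(H2)] For each bounded Lipschitz function $\eta:X\to\R$ there is a real field $\nabla\eta$ with $|\nabla\eta|\le\Lip(\eta)$ such that $\eta u\in V$ and $\nabla(\eta u)=\eta\nabla u+u\nabla\eta$ for all $u\in V$.
\item[(H3)] If $u_1,\dots,u_n\in V$ are real and $g:\R^n\to\R$ is Lipschitz with $g(0)=0$, then $v=g(u_1,\dots,u_n)\in V$ and $|\nabla v|^2\le\Lip(g)^2\sum_i|\nabla u_i|^2$. For real $u\in V$ we have $\nabla u=0$ a.e.\ on each level set, and $\nabla g(u)=g'(u)\nabla u$ if $g$ is piecewise affine with $g(0)=0$.
\item[(H4)] There is $q>2$ such that, whenever $r(B)<r_0$,
\[
\mu(B)^{-1/q}\|v\|_q\le Cr(B)\mu(B)^{-1/2}\|\nabla v\|\qquad(v\in V(B)).
\]
\end{enumerate}

By (H2) and (H3), the field $u\nabla\eta$ vanishes a.e.\ where $\eta=0$. By (H4) and H\"older's inequality,
\begin{equation}\label{friedrichs}
\|v\|\lesssim r(B)\|\nabla v\|\qquad(v\in V(B)).
\end{equation}
We only dilate balls by absolute factors. A ball is called \emph{small} if its radius is at most $cr_0$, where the absolute constant $c>0$ is taken so small that (H1) and (H4) apply to all dilates that occur.

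\subsection{Examples}

\begin{lemma}\label{lem:examples}
In the setting of Theorem~\ref{thm:main}, (H1)--(H4) hold with $X=\R^d$ and some $r_0=r_0(d,q,C_S)>0$. In the setting of Theorem~\ref{thm:mfd} they hold with $r_0=\infty$.
\end{lemma}

\begin{proof}
Only (H4) needs an argument; on a manifold we identify the tangent spaces by a measurable orthonormal frame.

Assume \eqref{GN} and let $v\in V(B)$, $r=r(B)$. Inserting $\|v\|\le|B|^{\theta/d}\|v\|_q$ gives $\|v\|\le Cr\|v\|_{W^{1,2}}$. For small $r$ this implies $\|v\|_{W^{1,2}}\le2\|\nabla v\|$. Then \eqref{GN} yields $\|v\|_q\le Cr^{1-\theta}\|\nabla v\|$, which is (H4).

In the second setting, Grigor'yan's theorem \cite{Gri} gives $c>0$ and $\nu>2$ such that the first Dirichlet eigenvalue of any open $U\subseteq B$ is at least $c\,r(B)^{-2}(\mu(B)/\mu(U))^{2/\nu}$. By \cite{BCLS}, this Faber--Krahn inequality implies the inequality in (H4) on $W^{1,2}_0(B)$ with $q=2\nu/(\nu-2)$. It remains to note that $V(B)\subseteq W^{1,2}_0(2B)$.
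\end{proof}

The stability properties in the definition of admissibility pass to closures by weak compactness. Hence the closure of the functions in $W^{1,2}(O)$ that vanish near $D$ is admissible. So is the space $W^{1,2}_D(O)$ of \cite{BEH}, which by mollification is the closure of the restrictions of Lipschitz functions with compact support in $\R^d\setminus D$.

\subsection{Trees}
Our substitute for dyadic cubes is a variant of a construction of Lang and Schlichenmaier \cite{LS}.

\begin{lemma}\label{lem:trees}
Consider a finite family of small balls whose radii are powers of $2$, such that balls of the same radius $r$ have centers at least $r/16$ apart. It splits into a bounded number of classes with the following property. Within each class there are open sets $B\subseteq Q_B\subseteq2B$ such that, if $B'\ne B$, $r(B')\le r(B)$ and $Q_{B'}\cap Q_B\ne\emptyset$, then $r(B')<r(B)$ and $32B'\subseteq Q_B$.
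\end{lemma}

\begin{proof}
By (H1) we can arrange that in each class the ratios of radii are powers of $2^{10}$, and that balls of the same radius $r$ have centers at least $128r$ apart. Fix a class. Call $B,B'$ adjacent if $32B$ meets $32B'$. An $s$-\emph{cluster} is the union of the balls $32B$ over a connected component of the adjacency graph on $\{B:r(B)\le s\}$.

We claim that $s$-clusters have diameter at most $128s$, and argue by induction on the radii $s$ that occur. Clusters made of smaller balls have diameter at most $s/8$, so they cannot link two balls of radius $s$. Thus an $s$-cluster involves at most one such ball, and its diameter is at most $64s+s/4$.

Let $Q_B$ be the union of $B$ and all $2^{-10}r(B)$-clusters that meet $B$. Then $Q_B\subseteq2B$, so sets of equal radius are disjoint. If $B'$ is smaller than $B$ and $32B'$ meets $Q_B$, then $32B'$ belongs to one of these clusters.
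\end{proof}

A \emph{tree} $\T$ is the family of sets $Q$ from one class, each labelled by its ball $B_Q$ of radius $r_Q$. We write $R<Q$ if $r_R<r_Q$ and $R\cap Q\ne\emptyset$. In this case $R\subseteq32B_R\subseteq Q$. Any two members are comparable or disjoint. The \emph{children} $\ch(Q)$ are the maximal $R<Q$; they need not cover $Q$. An \emph{antichain} is a family of pairwise disjoint members.

\section{The elliptic operator and its local solutions}\label{sec:operator}

For $u\in V^m$ let either $Su:=(u,\nabla u)$ or $Su:=\nabla u$, and let $K$ be the corresponding $L^2$-space of vector fields on $O$. Let $A$ be a bounded operator on $K$ given by pointwise multiplication, and assume that
\[
a(u,v):=(ASu,Sv)\quad\text{satisfies}\quad\Re a(u,u)\ge\lambda\|Su\|^2\qquad(u\in V^m).
\]
This form is closed and sectorial. We let $L$ be the associated maximal accretive operator in $L^2(O)^m$. Its adjoint arises in the same way from $A^*$ \cite[Ch.~VI]{Kato}.

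\begin{theorem}\label{thm:gen}
Assume (H1)--(H4), with $r_0=\infty$ if $S=\nabla$. Then $\dom(\sqrt L)=V^m$ and $\|\sqrt Lu\|\approx\|Su\|$. If $r_0<\infty$, the constants also depend on $r_0$.
\end{theorem}

The restriction on $r_0$ will only be used at the very end of the proof.

For $z\in V^m$ and a bounded real Lipschitz function $\eta$, regard $z\nabla\eta$ as an element of $K$. Then $a(z,\eta^2z)=(A(S(\eta z)-z\nabla\eta),S(\eta z)+z\nabla\eta)$, which gives Caccioppoli's inequality in the form
\begin{equation}\label{cacc}
\Re a(z,\eta^2z)\ge\tfrac\lambda2\|S(\eta z)\|^2-C\|z\nabla\eta\|^2.
\end{equation}
The same holds for the adjoint form. We call $h\in V^m$ an \emph{adjoint solution} in $U$ if $a(\phi,h)=0$ for all $\phi\in V(U)^m$.

Let $\T$ be a tree and $u\in V^m$. By \eqref{friedrichs} and the Lax--Milgram lemma there is for each $Q\in\T$ a unique $w_Q\in V(Q)^m$ with
\[
a(w_Q,\phi)=a(u,\phi)\qquad(\phi\in V(Q)^m).
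\]
We put
\[
w_Q':=w_Q-\sum_{R\in\ch(Q)}w_R.
\]
Decompositions of this kind are familiar from numerical homogenization \cite{Owh}.

\begin{lemma}\label{lem:telescope}
We have $\sum_Qr_Q^{-2}\|w_Q\|^2\lesssim\sum_Q\|Sw_Q'\|^2$.
\end{lemma}

\begin{proof}
Write $w_Q=\sum_{R\le Q}w_R'$ and group the terms by radius. Sets of equal radius are disjoint, so \eqref{friedrichs} and the Cauchy--Schwarz inequality give
\[
r_Q^{-2}\|w_Q\|^2\lesssim\sum_{R\le Q}\frac{r_R}{r_Q}\|Sw_R'\|^2.
\]
Now sum over $Q$.
\end{proof}

The following estimate is the core of the proof. For Hermitian $a$ it is just Bessel's inequality.

\begin{proposition}\label{prop:core}
For every tree and every $u\in V^m$ we have $\sum_Q\|Sw_Q'\|^2\lesssim\|Su\|^2$.
\end{proposition}

It will be proved in Section~\ref{sec:proof}.

\section{A Poincar\'e inequality up to finite rank}\label{sec:poincare}

This section does not involve the coefficients. We call $h\in V$ \emph{harmonic} in $U$ if $(\nabla h,\nabla\phi)=0$ for all $\phi\in V(U)$.

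\subsection{Harmonic functions}

\begin{lemma}\label{lem:harmonic}
There is a constant $N_0$ and, for each small ball $B$, a subspace $W_B\subseteq L^2(B)$ of dimension at most $N_0$ such that every $h$ harmonic in $4B$ satisfies
\[
\dist_{L^2(B)}(h,W_B)\lesssim r(B)\,\mu(B)^{-1/2}\int_{4B}|\nabla h|\,d\mu.
\]
\end{lemma}

\begin{proof}
After rescaling the metric, the gradient and the measure, we have $r(B)=\mu(B)=1$. It suffices to treat the set $\mathcal K$ of real $h$ that are harmonic in $4B$ and satisfy $\int_{4B}|\nabla h|\le1$.

\emph{Step 1: Two estimates for harmonic functions.} Let $h\in\mathcal K$, let $I$ be a bounded interval and put $g(s)=\int_0^s\one_I$. Test with $\eta g(h)$, where $\eta\ge0$ is a Lipschitz function equal to $1$ on $3B$ and to $0$ outside $4B$. Since $|g|\le|I|$, we get
\begin{equation}\label{trunc}
\int_{3B\cap\{h\in I\}}|\nabla h|^2\lesssim|I|.
\end{equation}

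Next, let $h$ be any real function harmonic in $4B$, and let $0\le\eta\le1$ be a Lipschitz function equal to $1$ on $B$ and to $0$ outside $2B$. Define $\vartheta\in(0,1)$ by $\frac12=\frac\vartheta q+2(1-\vartheta)$ and fix an integer $k$ with $k\vartheta\le k-1$. Testing with $\eta^{2k}h$ gives $\|\nabla(\eta^kh)\|\lesssim\|\eta^{k-1}h\|$. By (H4) and H\"older's inequality,
\[
\|\eta^kh\|_q\lesssim\|\eta^{k-1}h\|\le\|\eta^kh\|_q^\vartheta\,\|h\|_{L^{1/2}(2B)}^{1-\vartheta}.
\]
Consequently,
\begin{equation}\label{rh}
\|h\|_B\lesssim\|h\|_{L^{1/2}(2B)}.
\end{equation}

\emph{Step 2: Functions with small support.} There is a constant $c_0\in(0,1)$ such that for $v\in V$ with $0\le v\le1$,
\begin{equation}\label{dg}
\mu(3B\cap\{v>0\})\le c_0\quad\Longrightarrow\quad\mu(2B\cap\{v=1\})\le e:=\|\nabla v\|_{3B}^2.
\end{equation}
This is De Giorgi's iteration. Put $B_j=(2+2^{-j})B$, $t_j=1-2^{-j}$ and $a_j=\mu(B_j\cap\{v>t_j\})$. Apply (H4) to $\eta_j(v-t_j)_+$, where $\eta_j$ is a cut-off function between $B_{j+1}$ and $B_j$. This gives
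\[
a_{j+1}\le\big(C4^j(e+a_j)\big)^{q/2}.
\]
Either $a_j\le e$ for some $j$, or $a_{j+1}\le(2C4^ja_j)^{q/2}$ for all $j$. In the second case $a_j\to0$, provided $c_0$ is small. As $\mu(2B\cap\{v=1\})\le a_j$ for all $j$, we obtain \eqref{dg}.

\emph{Step 3: Almost linear dependence.} By (H1) we can fix a constant $n\in\mathbb N$ with $n>\mu(3B)/c_0$. We claim that for all $h_1,\dots,h_n\in\mathcal K$ there is a unit vector $c\in\R^n$ with
\begin{equation}\label{dependence}
\Big\|\sum_ic_ih_i\Big\|_B\lesssim1.
\end{equation}

Let $\Phi=(h_1,\dots,h_n)$ and let $\nu$ be the image of $\mu|_{3B}$ under $\Phi$. Denote balls in $\R^n$ by $\mathbb B$ and put
\[
\varrho(z):=1+\inf\{s>0:\nu(\mathbb B(z,s))>c_0\}.
\]
Select pairwise disjoint balls $\mathbb B(z,\varrho(z))$ successively, each time with radius at most twice the infimum of the radii still available. Each has $\nu$-measure larger than $c_0$, so the process stops after fewer than $n$ steps. Let $Z$ consist of the selected centers and the origin. Any ball $\mathbb B(z,\varrho(z))$ meets a selected ball of at most twice its radius, whence $\dist(z,Z)\le3\varrho(z)$.

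Suppose that $s:=\dist(z,Z)\ge12$. Then $\varrho(z)-1\ge s/4$, so $\nu(\mathbb B(z,s/5))\le c_0$. Take a $(10/s)$-Lipschitz function $0\le g\le1$ that equals $1$ on $\mathbb B(z,s/10)$ and $0$ outside $\mathbb B(z,s/5)$. Since $g(0)=0$, we have $v=g(\Phi)\in V$. By (H3) and \eqref{trunc}, $\|\nabla v\|_{3B}^2\lesssim1/s$. Now \eqref{dg} yields
\[
\mu\big(2B\cap\{\Phi\in\mathbb B(z,s/10)\}\big)\lesssim1/s.
\]
For $j\ge4$ the set $\{z:2^j\le\dist(z,Z)<2^{j+1}\}$ is covered by a bounded number of such balls. Summing over $j$, we find
\[
\int_{2B}\dist(\Phi,Z)^{1/2}\,d\mu\lesssim1.
\]
The span of $Z$ is a proper subspace of $\R^n$. If $c$ is a unit vector orthogonal to it, then $|c\cdot\Phi|\le\dist(\Phi,Z)$, and \eqref{dependence} follows from \eqref{rh}.

\emph{Step 4: Choice of $W_B$.} Let $\mathcal K_0\subseteq\mathcal K$ be finite. Choose $h_1,\dots,h_n\in\mathcal K_0$ successively so that $h_j$ has maximal distance $\rho_j$ in $L^2(B)$ from the span of its predecessors. Then $\rho_1\ge\dots\ge\rho_n$.

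If $\rho_n>0$, the Gram--Schmidt process gives $h_j=\sum_{i\le j}\rho_i\gamma_{ij}e_i$ with orthonormal $e_i$, $\gamma_{jj}=1$ and $|\gamma_{ij}|\le1$. The inverse of the triangular matrix $(\gamma_{ij})$ is bounded in terms of $n$. Hence $\|\sum_jc_jh_j\|_B\gtrsim\rho_n$ for all unit vectors $c$, and \eqref{dependence} shows $\rho_n\lesssim1$.

Thus $\mathcal K_0$ lies within bounded distance of a space of dimension less than $n$. Lemma~\ref{lem:selection} provides one space of dimension at most $2n$ that works for all of $\mathcal K$.
\end{proof}

\subsection{General functions}
With these spaces we define the Hilbertian seminorms
\[
\delta_B(u):=r(B)^{-1}\dist_{L^2(B)}(u,W_B).
\]

\begin{proposition}\label{prop:poincare}
Let $\mathcal B$ be a finite family of small balls whose radii are powers of $2$, such that the balls $\frac14B$ are pairwise disjoint. Put $\Omega=\bigcup_{B\in\mathcal B}8B$. Then
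\[
\sum_{B\in\mathcal B}\delta_B(u)^2\lesssim\|\nabla u\|_\Omega^2\qquad(u\in V).
\]
\end{proposition}

The balls $B$ themselves may have unbounded overlap, so this is much stronger than the estimate for a single ball.

\begin{proof}
By Lemma~\ref{lem:trees}, applied to the balls $4B$, we may assume that there is a tree of sets $4B\subseteq U\subseteq8B$. Let $\pi_U$ be the orthogonal projection in $L^2(O;E)$ onto the closed subspace $\nabla V(U)$, and put $f=\one_\Omega\nabla u$. The local solutions for the form $(\nabla\cdot\,,\nabla\cdot)$ satisfy $\nabla w_U=\pi_Uf$, and $u-w_U$ is harmonic in $4B$. Lemma~\ref{lem:harmonic} gives
\begin{equation}\label{three}
\delta_B(u)\lesssim r(B)^{-1}\|w_U\|+\mu(U)^{-1/2}\int_U|f|+\mu(U)^{-1/2}\int_U|\pi_Uf|.
\end{equation}
We bound the $\ell^2$-norm of each of the three terms by $C\|f\|$.

For the first term we use Lemma~\ref{lem:telescope}, noting that the projections $\pi_U-\sum_{U'\in\ch(U)}\pi_{U'}$ are mutually orthogonal.

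For the second term, the maximal operator $g\mapsto\max_U\one_U\,\mu(U)^{-1}\int_U|g|$ is bounded on $L^2$ by Doob's inequality. The balls $\frac14B\subseteq U$ are disjoint and have measure comparable to $\mu(U)$. Therefore
\[
\sum_U\mu(U)^{-1}\Big(\int_U|g|\Big)^2\lesssim\|g\|^2\qquad(g\in L^2),
\]
as required. The dual form of this estimate is
\begin{equation}\label{sparse}
\Big\|\sum_Uc_U\one_U\Big\|^2\lesssim\sum_Uc_U^2\,\mu(U)\qquad(c_U\ge0).
\end{equation}

For the third term, choose fields $\sigma_U$ with $|\sigma_U|\le\one_U$ and $\int_U|\pi_Uf|=(f,\pi_U\sigma_U)$. If $U'\le U$, then $\pi_U\pi_{U'}=\pi_{U'}$, and so
\[
|(\pi_U\sigma_U,\pi_{U'}\sigma_{U'})|=|(\sigma_U,\pi_{U'}\sigma_{U'})|\le\mu(U')=(\one_U,\one_{U'}).
\]
For disjoint $U,U'$ the inner product vanishes. With $c_U=\mu(U)^{-1}\int_U|\pi_Uf|$ we obtain
\[
\sum_Uc_U^2\,\mu(U)=\Big(f,\sum_Uc_U\pi_U\sigma_U\Big)\le\|f\|\,\Big\|\sum_Uc_U\one_U\Big\|,
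\]
and \eqref{sparse} completes the proof.
\end{proof}

\section{Approximation of gradients of solutions}\label{sec:approx}

Fix a tree $\T$. For $h\in V^m$ put $\delta_Q(h)^2:=\sum_{i=1}^m\delta_{4B_Q}(h^i)^2$, where $h^i$ are the components of $h$. If $\F$ is an antichain of sets $R<Q$, then the balls $B_R$ are disjoint and $32B_R\subseteq Q$. Hence Proposition~\ref{prop:poincare} gives a constant $C_0$ such that
\begin{equation}\label{antichain}
\sum_{R\in\F}\delta_R(h)^2\le C_0\|Sh\|_Q^2\qquad(h\in V^m).
\end{equation}
For solutions there is a compact estimate in the opposite direction.

\begin{lemma}\label{lem:compact}
For each $\eps>0$ there is $n(\eps)\in\mathbb N$ with the following property. For every $Q\in\T$, the inequality $\|Sh\|_Q^2\le\eps\,\delta_Q(h)^2$ holds on a subspace of codimension at most $n(\eps)$ in the space of adjoint solutions in $4B_Q$.
\end{lemma}

\begin{proof}
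Write $B=B_Q$ and $r=r_Q$, and let $\kappa\le\frac1{16}$ be a power of $2$. Cover $3B$ by the balls $B_j$ of radius $\kappa r$ centered in a maximal $\kappa r$-separated subset of $3B$. Their number is bounded in terms of $\kappa$. The balls $8B_j$ lie in $\frac72B$, and their overlap is bounded independently of $\kappa$.

Require that each component of $h$ be orthogonal to $W_{4B}$ and to all $W_{B_j}$. We use \eqref{cacc}, then Proposition~\ref{prop:poincare} for each single ball $B_j$, and then \eqref{cacc} again:
\[
\|Sh\|_Q\lesssim r^{-1}\|h\|_{3B}\lesssim\kappa\|\nabla h\|_{\frac72B}\lesssim\kappa r^{-1}\|h\|_{4B}=4\kappa\,\delta_Q(h).
\]
It remains to choose $\kappa$ small.
\end{proof}

Let $\G_Q$ be the closure in $K$ of $\{\one_QSh:h\text{ is an adjoint solution in }Q\}$. Clearly $\one_R\G_Q\subseteq\G_R$ if $R<Q$.

\begin{proposition}\label{prop:approx}
There are a constant $N$ and subspaces $Y_Q\subseteq K$ of dimension at most $N$ such that
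\[
\sum_{Q\le P}\dist(\one_Qy,Y_Q)^2\lesssim\|y\|^2\qquad(P\in\T,\ y\in\G_P).
\]
\end{proposition}

\begin{proof}
The term $Q=P$ is harmless. By density and Lemma~\ref{lem:selection} it suffices to prove the following, for some constant $N_1$. Given finitely many $P_i\in\T$ and adjoint solutions $h_i$ in $P_i$ with $\sum_i\|Sh_i\|_{P_i}^2\le1$, there are spaces $Y_Q$ of dimension at most $N_1$, now allowed to depend on these data, such that
\[
\sum_Q\sum_{i\in I_Q}\dist(\one_QSh_i,Y_Q)^2\lesssim1,\qquad\text{where }I_Q:=\{i:P_i>Q\}.
\]

For $c\in\C^{I_Q}$ the function $h^c:=\sum_ic_ih_i$ is an adjoint solution in $4B_Q$. Define matrices $0\le M_Q\le M_Q'$ on $\C^{I_Q}$ by
\[
(M_Qc,c)=\|Sh^c\|_Q^2,\qquad(M_Q'c,c)=\|Sh^c\|_Q^2+\delta_Q(h^c)^2.
\]
Let $\tail_k(M)$ denote the sum of all eigenvalues of $M$ except the $k$ largest. By the singular value decomposition, the minimum of $\sum_{i\in I_Q}\dist(\one_QSh_i,Y)^2$ over spaces $Y$ of dimension at most $N_1$ equals $\tail_{N_1}(M_Q)$. Our goal is therefore
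\begin{equation}\label{goal}
\sum_Q\tail_{N_1}(M_Q)\lesssim1.
\end{equation}

\emph{Step 1: A telescoping quantity.} For a finite family $\mathbf g=(g_j)$ in $V^m$ put
\[
\N_Q(\mathbf g):=\sum_j\|Sg_j\|_Q^2+\max_\F\sum_j\sum_{R\in\F}\delta_R(g_j)^2,
\]
where $\F$ runs through all antichains of sets $R\le Q$. Define $\N_Q^-$ in the same way, using only sets $R<Q$. Both quantities are subadditive under concatenation of families. With $C_1=1+C_0$, the definition and \eqref{antichain} give
\begin{equation}\label{super}
\sum_{R\in\ch(Q)}\N_R(\mathbf g)\le\N_Q^-(\mathbf g)\le\min\Big\{\N_Q(\mathbf g),\ C_1\sum_j\|Sg_j\|_Q^2\Big\}.
\end{equation}

For $k\ge0$ let $\tau_k(Q)$ be the infimum of $\N_Q((h^c)_{c\in\mathcal O})$ over all orthonormal systems $\mathcal O\subseteq\C^{I_Q}$ with at least $\#I_Q-k$ elements. Define $\tau_k^-(Q)$ likewise with $\N_Q^-$. Then $\tau_k^-(Q)\le\tau_k(Q)$.

If $R\in\ch(Q)$, then $I_R$ is the disjoint union of $I_Q$ and $\{i:P_i=Q\}$. Any system $\mathcal O$ allowed for $Q$ becomes allowed for $R$ once we add the unit vectors of the new indices. Hence \eqref{super} yields
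\[
\sum_{R\in\ch(Q)}\tau_k(R)\le\tau_k^-(Q)+C_1\sum_{i:\,P_i=Q}\|Sh_i\|_Q^2.
\]
For maximal $Q$ we have $I_Q=\emptyset$ and $\tau_k(Q)=0$. Summing over the tree, we obtain
\begin{equation}\label{drop}
\sum_Q\big(\tau_k(Q)-\tau_k^-(Q)\big)\le C_1\qquad(k\ge0).
\end{equation}

\emph{Step 2: For each $Q$ some index drops.} The minimum of $\sum_{c\in\mathcal O}(Mc,c)$ over the above systems is $\tail_k(M)$. Taking $\F=\{Q\}$ for the first inequality and using \eqref{super} for the second, we find
\[
\tau_k(Q)\ge\tail_k(M_Q'),\qquad\tau_k^-(Q)\le C_1\tail_k(M_Q).
\]
By Lemma~\ref{lem:compact} we have $M_Q\le\eps M_Q'$ on a subspace of codimension at most $n(\eps)$, for every $\eps>0$. Lemma~\ref{lem:tails} gives a constant $N_1$ and, for each $Q$, an index $k\le N_1$ with $\tail_k(M_Q)\le(2C_1)^{-1}\tail_k(M_Q')$. For this index,
\[
\tau_k(Q)-\tau_k^-(Q)\ge\tfrac12\tail_k(M_Q')\ge\tfrac12\tail_{N_1}(M_Q).
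\]
All terms in \eqref{drop} are non-negative, so summing \eqref{drop} over $0\le k\le N_1$ proves \eqref{goal}.
\end{proof}

\section{A $T(b)$ theorem on trees}\label{sec:tb}

\begin{theorem}\label{thm:tb}
Let $\T$ be a tree. For $Q\in\T$ let $\cH_Q$ be a closed subspace of $\one_QK$ with orthogonal projection $p_Q$, and let $T_Q$ be an operator from $\cH_Q$ into a Hilbert space. Suppose that there are $N,M\ge1$ such that for all $Q$:
\begin{enumerate}
\item[(i)] $\one_R\cH_Q\subseteq\cH_R$ whenever $R<Q$.
\item[(ii)] $\|T_Q\|\le M$, and there is a subspace $Y_Q\subseteq\cH_Q$ of dimension at most $N$ with $\dist(x,Y_Q)\le\|T_Qx\|$ for all $x\in\cH_Q$.
\item[(iii)] For each $x\in\cH_Q$ there is $F_x\in K$ with $p_QF_x=x$ and
\[
\|F_x\|^2+\sum_{R\le Q}\|T_Rp_RF_x\|^2\le M\|x\|^2.
\]
\end{enumerate}
Then $\sum_Q\|T_Qp_QF\|^2\le C(N,M)\|F\|^2$ for all $F\in K$.
\end{theorem}

\begin{proof}
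Define operators on $K$ by
\[
\Sigma_Q:=\sum_{R\le Q}(T_Rp_R)^*T_Rp_R,\qquad\Gamma_Q:=1-(1+\Sigma_Q)^{-1},
\]
and let $G_Q:=p_Q\Gamma_Q|_{\cH_Q}$. For $x\in\cH_Q$, assumption (iii) gives
\[
\|x\|^2=(x,F_x)\le\big((1+\Sigma_Q)^{-1}x,x\big)^{1/2}M^{1/2}\|x\|.
\]
Therefore
\begin{equation}\label{gap}
0\le G_Q\le1-M^{-1}.
\end{equation}

For operators $P\ge1$ and $D\ge0$ we have
\[
P^{-1}-(P+D)^{-1}\ge(P+D)^{-1}D(P+D)^{-1}.
\]
Indeed, with $z=(P+D)^{-1}y$ we get $(P^{-1}y,y)\ge2\Re(y,z)-(Pz,z)=(y,z)+(Dz,z)$. We apply this with $P=1+\sum_{R\in\ch(Q)}\Sigma_R$ and $P+D=1+\Sigma_Q$. Since $\Sigma_R=\one_R\Sigma_R\one_R$ and the children are disjoint, $1-P^{-1}=\sum_{R\in\ch(Q)}\Gamma_R$. For $y\in\cH_Q$ we obtain
\begin{equation}\label{increment}
(\Gamma_Qy,y)\ge\sum_{R\in\ch(Q)}(\Gamma_R\one_Ry,\one_Ry)+\|T_Q(1-G_Q)y\|^2.
\end{equation}

Fix $F\in K$ and $j>0$, and consider the Bellman function
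\[
\beta_Q:=\max_{y\in\cH_Q}\big\{2\Re(F,y)-\|y\|^2-j(\Gamma_Qy,y)\big\}\ge0.
\]
The maximum is attained at $y_Q=(1+jG_Q)^{-1}p_QF$. By (i), $\one_Ry_Q$ is a competitor for $\beta_R$ if $R\in\ch(Q)$. On the remaining set $Q^\circ:=Q\setminus\bigcup\ch(Q)$ we use $2\Re(F\cdot\overline{y_Q})-|y_Q|^2\le|F|^2$. Then \eqref{increment} gives
\[
\beta_Q+j\|T_Q(1-G_Q)y_Q\|^2\le\sum_{R\in\ch(Q)}\beta_R+\|F\|_{Q^\circ}^2.
\]
The sets $Q^\circ$ are disjoint, so summation over $Q$ leads to
\begin{equation}\label{bellman}
j\sum_Q\big\|T_Q(1-G_Q)(1+jG_Q)^{-1}p_QF\big\|^2\le\|F\|^2.
\end{equation}

The sum in the assertion is the one in \eqref{bellman} at $j=-1$. In view of (ii) and \eqref{gap}, Lemma~\ref{lem:extrapolation} bounds each of its terms by the corresponding terms for $j=1,\dots,N+1$. This proves the theorem.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{Proof of Proposition~\ref{prop:core}}
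Put
\[
\cH_Q:=\{y\in\one_QK:\one_Ry\in\G_R\text{ for all }R\in\ch(Q)\}.
\]
For $R<Q$ we have $\one_R\cH_Q\subseteq\G_R\subseteq\cH_R$, so condition (i) of Theorem~\ref{thm:tb} holds. Let $Y_Q$ be the spaces from Proposition~\ref{prop:approx}. Replacing $Y_Q$ by $p_QY_Q$ does not increase distances from elements of $\cH_Q$, so we may assume $Y_Q\subseteq\cH_Q$. We consider two orthogonal projections in $K$:
\[
\Xi_Q\ \text{ onto }\ \cH_Q\ominus Y_Q,\qquad\Theta_Q\ \text{ onto }\ \cH_Q\cap S(V(Q)^m).
\]
We apply Theorem~\ref{thm:tb} twice.

\emph{Step 1: $T_Q=\Xi_Q$.} Condition (ii) is obvious. In (iii) take $F_x=x$. For $R<Q$ we have $\|\Xi_Rx\|=\dist(\one_Rx,Y_R)$. Thus (iii) follows from Proposition~\ref{prop:approx}, applied to $\one_Px\in\G_P$ for each child $P$ of $Q$. We conclude that
\begin{equation}\label{first}
\sum_Q\|\Xi_QF\|^2\lesssim\|F\|^2\qquad(F\in K).
\end{equation}

\emph{Step 2: $T_Q=(\Xi_Q,\Theta_Q)$.} Again (ii) is obvious. Given $x\in\cH_Q$ and $P\in\ch(Q)$, let $\phi_P\in V(P)^m$ solve $a(\phi_P,\chi)=(x,S\chi)$ for all $\chi\in V(P)^m$. Put
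\[
F_x:=x-\sum_{P\in\ch(Q)}AS\phi_P.
\]
Since $\|S\phi_P\|\le\lambda^{-1}\|x\|_P$, we have $\|F_x\|\lesssim\|x\|$. The field $AS\phi_P$ vanishes outside $P$ and is orthogonal to $\G_P$, by the definition of adjoint solutions. Hence it is orthogonal to $\cH_Q$, and $p_QF_x=x$.

By construction $F_x$ is orthogonal to $S(V(P)^m)$ for each child $P$. Therefore $\Theta_RF_x=0$ for all $R<Q$. Together with \eqref{first} this proves (iii), and we obtain
\begin{equation}\label{second}
\sum_Q\|\Theta_QF\|^2\lesssim\|F\|^2\qquad(F\in K).
\end{equation}

\emph{Step 3: Conclusion.} For $R\in\ch(Q)$ let $\chi_R\in V(R)^m$ solve $a(\phi,\chi_R)=a(\phi,w_Q')$ for all $\phi\in V(R)^m$. Then
\[
\psi:=w_Q'-\sum_{R\in\ch(Q)}\chi_R\in V(Q)^m
\]
is an adjoint solution in each child, and $\|S\psi\|\lesssim\|Sw_Q'\|$. In particular, $S\psi$ is in the range of $\Theta_Q$. Since $a(w_Q',\chi_R)=0$ and $a(w_R,\psi)=0$ for all children $R$, we have
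\[
a(w_Q',w_Q')=a(w_Q',\psi)=a(w_Q,\psi)=a(u,\psi)=(\Theta_QASu,S\psi).
\]
Thus $\|Sw_Q'\|\lesssim\|\Theta_QASu\|$, and \eqref{second} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:gen}}
Let $u\in V^m$ and $v_t:=t^2L(1+t^2L)^{-1}u=u-(1+t^2L)^{-1}u$, so that
\[
a(v_t,\phi)+t^{-2}(v_t,\phi)=a(u,\phi)\qquad(\phi\in V^m).
\]
We first show that
\begin{equation}\label{square}
\int_0^\infty\|v_t\|^2\,\frac{dt}{t^3}\lesssim\|Su\|^2.
\end{equation}

Let $\mathcal B_k$ be the family of balls of radius $2^{-k}$ centered in a maximal $2^{-k-1}$-separated subset of $X$. Fix $k_0\le k_1$ such that the balls in $\mathcal B_{k_0}$ are small. For $k\ge k_0$ the balls of $\mathcal B_k$ have bounded overlap, and the concentric balls of half the radius cover $X$. Let $\mathcal B$ be a finite subfamily of $\bigcup_{k=k_0}^{k_1}\mathcal B_k$, and split it into trees by Lemma~\ref{lem:trees}. Put $J_k:=(\kappa2^{-k-1},\kappa2^{-k}]$, with $\kappa\in(0,1)$ to be chosen.

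Let $B\in\mathcal B\cap\mathcal B_k$, $Q=Q_B$ and $t\in J_k$. The function $z=v_t-w_Q$ satisfies
\[
a(z,\phi)+t^{-2}(z,\phi)=-t^{-2}(w_Q,\phi)\qquad(\phi\in V(Q)^m).
\]
Take $\phi=\eta^2z$ with a cut-off function $\eta$ between $\frac12B$ and $B$. By \eqref{cacc} we get $\|\eta z\|^2\le C\kappa^2\|z\|_B^2+\|w_Q\|\|\eta z\|$, and hence
\[
\|v_t\|_{\frac12B}^2\le C\kappa^2\|v_t\|_B^2+C\|w_Q\|^2.
\]
Integrate over $J_k$ against $t^{-3}dt$ and sum over $\mathcal B$. The contribution of the last term is at most $C\kappa^{-2}\|Su\|^2$ by Lemma~\ref{lem:telescope} and Proposition~\ref{prop:core}. Letting $\mathcal B$ exhaust $\bigcup_{k=k_0}^{k_1}\mathcal B_k$, we find
\[
I:=\sum_{k=k_0}^{k_1}\int_{J_k}\|v_t\|^2\,\frac{dt}{t^3}\le C\kappa^2I+C\kappa^{-2}\|Su\|^2.
\]
As $\|v_t\|\le2\|u\|$, we have $I<\infty$. A small choice of $\kappa$ gives $I\lesssim\|Su\|^2$, and we let $k_1\to\infty$. If $r_0=\infty$, we also let $k_0\to-\infty$. Otherwise $Su=(u,\nabla u)$, and the remaining large $t$ are controlled by $\|v_t\|\le2\|u\|$. This proves \eqref{square}.

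The rest is standard. By McIntosh's theorem \cite{Mc}, see also \cite[Ch.~7]{Haase}, a maximal accretive operator satisfies
\[
\|f\|^2\approx\int_0^\infty\|t\sqrt L(1+t^2L)^{-1}f\|^2\,\frac{dt}t
\]
for all $f$ in the closure of its range. For $u\in\dom(L)$ we take $f=\sqrt Lu$, and \eqref{square} gives $\|\sqrt Lu\|\lesssim\|Su\|$. Since $\dom(L)$ is dense in $V^m$, it follows that $V^m\subseteq\dom(\sqrt L)$ with the same bound. The same holds for $L^*$. Consequently, for $u\in\dom(L)$,
\[
\lambda\|Su\|^2\le|(Lu,u)|=|(\sqrt Lu,\sqrt{L^*}u)|\lesssim\|\sqrt Lu\|\,\|Su\|.
\]
Since $\dom(L)$ is a core for $\sqrt L$, we obtain $\dom(\sqrt L)\subseteq V^m$ and the reverse estimate. \qed

\subsection{Proof of the results in the introduction}
Theorems~\ref{thm:main} and~\ref{thm:mfd} follow from Theorem~\ref{thm:gen} and Lemma~\ref{lem:examples}.

For Corollary~\ref{cor}, observe that the inequality $\|f\|_{d/(d-1)}\le C\|f\|_{W^{1,1}(O)}$ for $f=|u|^2$ implies \eqref{GN} with $q=2d/(d-1)$ and $\theta=\frac12$. In case (1) this inequality holds for all $f\in W^{1,1}(O)$, by \cite{Boj} for John domains and by \cite[Thm.~4.12]{AF} under the cone condition. In case (2) it holds for restrictions of functions in $C_0^\infty(\R^d\setminus D)$, because the extension operator of \cite{BBHT} is bounded from $W^{1,1}_D(O)$ to $W^{1,1}(\R^d)$; see \cite[Sec.~2]{BEH} for its applicability. In case (3) it holds on $C_0^\infty(O)$. In the last two cases \eqref{GN} extends to $V$ by density. \qed

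\appendix
\section{Three lemmas on Hilbert spaces}

The first lemma is a minimax argument.

\begin{lemma}\label{lem:selection}
Let $H_\alpha$ be finitely many Hilbert spaces and let $\mathcal K\subseteq\bigoplus_\alpha H_\alpha$. Suppose that for any finitely many $x^i\in\mathcal K$ and weights $t_i\ge0$ with sum $1$ there are subspaces $Y_\alpha\subseteq H_\alpha$ of dimension at most $N$ with $\sum_it_i\sum_\alpha\dist(x^i_\alpha,Y_\alpha)^2\le C$. Then there are subspaces $Y_\alpha$ of dimension at most $2N$ with $\sum_\alpha\dist(x_\alpha,Y_\alpha)^2\le2C$ for all $x\in\mathcal K$.
\end{lemma}

\begin{proof}
The set $\mathcal P$ of families $P=(P_\alpha)$ of operators with $0\le P_\alpha\le1$ and $\operatorname{tr}P_\alpha\le N$ is convex and compact in the weak operator topology. The functions $\varphi_x(P):=\sum_\alpha((1-P_\alpha)x_\alpha,x_\alpha)$ are affine and continuous on it.

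Given $x^1,\dots,x^n\in\mathcal K$, the compact convex set $\{(\varphi_{x^i}(P))_i:P\in\mathcal P\}$ meets $(-\infty,C]^n$. Otherwise a separating hyperplane would give weights that violate the assumption. By compactness there is $P\in\mathcal P$ with $\varphi_x(P)\le C$ for all $x\in\mathcal K$. Let $Y_\alpha$ be the spectral subspace of $P_\alpha$ for $(\frac12,1]$.
\end{proof}

\begin{lemma}\label{lem:tails}
Let $\eta>0$ and a function $n:(0,\infty)\to\mathbb N$ be given. There is $N_1$ with the following property. If $0\le M\le M'$ are matrices such that, for every $\eps>0$, we have $M\le\eps M'$ on a subspace of codimension at most $n(\eps)$, then $\tail_k(M)\le\eta\tail_k(M')$ for some $0\le k\le N_1$.
\end{lemma}

\begin{proof}
Write $M=(M')^{1/2}H(M')^{1/2}$, where $0\le H\le1$ vanishes on the kernel of $M'$. Let $s_i,s_i',\xi_i$ be the eigenvalues of $M,M',H$ in decreasing order, continued by zero. The min-max principle gives
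\[
s_{i+n(\eps)}\le\eps s_i',\qquad\xi_{1+n(\eps)}\le\eps.
\]
Suppose that $\tail_k(M)>\eta\tail_k(M')$ for all $k\le N_1$, and put $j=n(\eta/2)$. For these $k$,
\[
\tail_{k+j}(M)\le\tfrac\eta2\tail_k(M')\le\tfrac12\tail_k(M).
\]
It follows that $2js_{k+1}\ge\tail_k(M)>\eta s_{k+1}'$. In particular, $s'_{k+1}\ge s_{k+1}>0$. Horn's inequality $\prod_{i\le l}s_i\le\prod_{i\le l}s_i'\xi_i$, see \cite[Thm.~3.3.4]{HJ}, now yields
\[
\Big(\frac\eta{2j}\Big)^{N_1+1}\le\prod_{i\le N_1+1}\xi_i.
\]
Since $\xi_i\le1$, and $\xi_i\le\eta/(4j)$ for $i>n(\eta/(4j))$, this fails for large $N_1$.
\end{proof}

\begin{lemma}\label{lem:extrapolation}
Let $M\ge1$ and let $0\le G\le1-M^{-1}$ be an operator on a Hilbert space $H$. Let $T$ be an operator from $H$ into a Hilbert space with $\|T\|\le M$. Suppose that $\dist(z,Y)\le\|Tz\|$ for all $z\in H$, where $Y\subseteq H$ has dimension at most $N$. Then
\[
\|Tx\|\le C(N,M)\max_{1\le j\le N+1}\big\|T(1-G)(1+jG)^{-1}x\big\|\qquad(x\in H).
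\]
\end{lemma}

\begin{proof}
Call the maximum $\eps$. In this proof constants depend only on $N$ and $M$. Put
\[
y:=(1-G)\prod_{j=1}^{N+1}(1+jG)^{-1}x,\qquad f(\zeta):=\frac1{1-\zeta}\prod_{j=1}^{N+1}(1+j\zeta),
\]
so that $x=f(G)y$. Fix a norm on the space $\mathcal P_N$ of polynomials of degree at most $N$. The polynomials $\prod_{i\ne j}(1+i\zeta)$, $1\le j\le N+1$, form a basis of it. Hence
\begin{equation}\label{poly}
\|T\pi(G)y\|\lesssim\eps\|\pi\|\qquad(\pi\in\mathcal P_N).
\end{equation}
Since $\dim\mathcal P_N>\dim Y$, there is $\pi\in\mathcal P_N$ of norm $1$ with $\pi(G)y\perp Y$. For this polynomial,
\[
\|\pi(G)y\|=\dist(\pi(G)y,Y)\le\|T\pi(G)y\|\lesssim\eps.
\]

There is a radius $\rho\in[1-\frac1{2M},1-\frac1{4M}]$ such that $|\pi|\gtrsim1$ on the circle $|w|=\rho$. Indeed, $\max_\rho\min_{|w|=\rho}|\pi(w)|$ is a positive continuous function of $\pi$ on the unit sphere of $\mathcal P_N$. Cauchy's formula on this circle gives $f=\pi_1+g\pi$ on $[0,1-M^{-1}]$, where
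\begin{align*}
\pi_1(\zeta)&=\frac1{2\pi i}\oint\frac{f(w)}{\pi(w)}\,\frac{\pi(w)-\pi(\zeta)}{w-\zeta}\,dw,\\
g(\zeta)&=\frac1{2\pi i}\oint\frac{f(w)}{\pi(w)(w-\zeta)}\,dw.
\end{align*}
Here $\pi_1\in\mathcal P_N$ has bounded norm and $g$ is uniformly bounded on $[0,1-M^{-1}]$. By \eqref{poly} we conclude that
\[
\|Tx\|\le\|T\pi_1(G)y\|+M\|g(G)\|\,\|\pi(G)y\|\lesssim\eps.\qedhere
\]
\end{proof}

\end{document}
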